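\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\mrg}{\textsf{MRG}\xspace}
\newcommand{\rdo}{\textsf{RDO}\xspace}
\newcommand{\ranking}{\textsf{Ranking}\xspace}
\newcommand{\E}{\mathbf{E}}
\newcommand{\La}{L^{\mathrm a}}
\newcommand{\Ls}{L^{\mathrm s}}
\newcommand{\eps}{\varepsilon}

\title{When Do Random Preferences Help in Randomized Greedy Matching?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsf{Modified Randomized Greedy} algorithm (\mrg) of Aronson, Dyer, Frieze and Suen (RSA 1995) repeatedly matches a random free vertex to a random free neighbor. Its approximation ratio was known to lie between $0.531$ and $2/3$. The lower bound, due to Tang, Wu and Zhang (STOC 2020), holds even when the neighbor is chosen by fixed adversarial preferences, a variant called \rdo. They asked whether choosing the neighbor at random helps in the worst case.

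We show that it helps on general graphs and does not help on bipartite graphs. On bipartite graphs we determine the ratios of both algorithms exactly. They equal the same constant $\Gamma\in[0.639,0.640]$, which is defined by an explicit integral equation. In particular, the bound $2/3$ is not tight. On general graphs we prove that \mrg is $0.606$-approximate, while the ratio of \rdo is below $0.596$. The best published guarantee of any algorithm for oblivious matching on general graphs was $0.560$.
\end{abstract}

\section{Introduction}

Pick a free vertex uniformly at random, match it to a uniformly random free neighbor, and repeat. This is the \textsf{Modified Randomized Greedy} algorithm (\mrg). It outputs a maximal matching, so it finds at least half of the optimum. Aronson, Dyer, Frieze and Suen~\cite{ADFS} proved that its worst-case ratio is strictly larger than $1/2$. It was the first greedy rule known to have this property: matching a uniformly random \emph{edge} does not~\cite{DF}. The true ratio of \mrg has remained unknown, on bipartite as well as on general graphs.

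Rules of this kind are the subject of the \emph{oblivious matching} problem~\cite{GT,CCWZ}. The algorithm knows the vertices of a graph $G=(V,E)$ but not its edges. It probes pairs of vertices in an order of its choice, and must take every edge that it finds between two free vertices. It is \emph{$r$-approximate} if on every graph the expected size of its matching is at least $r$ times the maximum size. Its \emph{ratio} is the largest such $r$.

\subsection{Prior Works}

The algorithms studied for this problem let the vertices act one at a time, in a \emph{decision order}. A vertex that is free when it acts takes the first free neighbor in its \emph{preference order}. In \mrg all these orders are independent and uniform. In \ranking~\cite{KVV} one uniform permutation serves as all of them. In \textsf{Random Decision Order} (\rdo)~\cite{TWZ} the decision order is uniform and an adversary fixes the preferences in advance. Since \mrg is a mixture of instances of \rdo, every guarantee for \rdo holds for \mrg.

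Aronson et al.~\cite{ADFS} proved the bound $1/2+1/400000$ for \mrg. Poloczek and Szegedy~\cite{PS} stated the bound $1/2+1/256$, and a gap in their proof was reported in~\cite{CCWZ}. Tang, Wu and Zhang~\cite{TWZ} proved that \rdo is $0.639$-approximate on bipartite graphs and $0.531$-approximate on general graphs. These remained the best guarantees for \mrg, and the best upper bound for \mrg was $2/3$~\cite{DF,PS}; see the summary in~\cite{DY}. For \rdo, the paper~\cite{TWZ} gives the upper bound $5/8$ on general graphs and reports an experimental value of $0.646$ on bipartite graphs. Its first open question is whether \mrg has a strictly larger ratio than \rdo.

Recent progress on general graphs has come from \ranking. Its guarantee was raised to $0.5469$ by Derakhshan, Roghani, Saneian and Yu~\cite{DRSY}, and then to $0.560$ by Derakhshan and Yu~\cite{DY}.

\begin{table}[h]
\centering
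\begin{tabular}{|c|c|c|c|c|}
\hline
& \multicolumn{2}{c|}{Bipartite} & \multicolumn{2}{c|}{General}\\ \cline{2-5}
& Before & This paper & Before & This paper\\ \hline
\mrg & $[0.639,\,2/3]$ & $=\Gamma$ & $[0.531,\,2/3]$ & $[\mathbf{0.606},\,\mathbf{0.640}]$\\ \hline
\rdo & $[0.639,\,2/3]$ & $=\Gamma$ & $[0.531,\,0.625]$ & $[0.531,\,\mathbf{0.596}]$\\ \hline
\end{tabular}
\caption{Proved bounds on the two ratios. Here $0.639\le\Gamma\le 0.640$.}
\end{table}

\subsection{Our Contributions}

We first settle the bipartite case for both algorithms.

\begin{theorem}\label{thm:bip}
On bipartite graphs, the ratios of \mrg and \rdo both equal the constant $\Gamma$ of Definition~\ref{def:gamma}. It satisfies $0.639\le\Gamma\le0.640$.
\end{theorem}

So random preferences give no worst-case advantage on bipartite graphs. Our second result shows that they do give one in the presence of odd cycles.

\begin{theorem}\label{thm:gen}
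\mrg is $0.606$-approximate on general graphs.
\end{theorem}

This improves on the bound $0.531$ for \mrg and on the bound $0.560$ for the oblivious matching problem~\cite{DY}. No analysis that allows arbitrary preferences can reach this value.

\begin{theorem}\label{thm:rdo}
The ratio of \rdo on general graphs is less than $0.596$.
\end{theorem}

Together, the three theorems answer the question of~\cite{TWZ}.

\begin{corollary}
The ratio of \mrg is strictly larger than that of \rdo on general graphs, and equal to it on bipartite graphs.
\end{corollary}

The numerical estimate $\Gamma\ge0.639$ comes from~\cite[Theorem 1.1]{TWZ}, whose proof solves a linear program by computer. All our own proofs can be checked by hand.

\subsection{Our Techniques}

Both lower bounds use gain sharing~\cite{DJK} in the form of~\cite{TWZ}. Each matched edge distributes one unit of gain, and we bound the expected gain of every pair $(u,v)$ in a fixed maximum matching. We call $u$ and $v$ \emph{partners}.

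\paragraph{Bipartite Graphs.}
The analysis of~\cite{TWZ} describes a pair by two threshold times. We write its bounds as the exact gains of two kinds of \emph{model pairs}. For a target ratio $r$, we solve for the sharing function that makes the first kind tight. If every pair of the second kind then gains more than $r$, we obtain a proof that \rdo is $r$-approximate. Otherwise we assemble the model pairs into a graph on which the ratio is at most $r$. This graph seems to need adversarial preferences. We enforce them on \mrg by using edge densities of widely different scales, so that a uniform neighbor is almost always a neighbor of the intended kind.

\paragraph{General Graphs.}
Suppose that $v$ is matched first, to a vertex other than $u$. In a bipartite graph this cannot hurt $u$, compared with a run in which $v$ is absent. In a general graph it can: the two runs differ in one free vertex at all times, and the missing vertex may become the last neighbor of $u$.

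Huang et al.~\cite{HKTWZZ} and Tang et al.~\cite{TWZ} handle this by letting an acting vertex compensate a \emph{victim}. The compensation must be small, because every acting vertex may have to pay it. Our main observation is that under uniform choices, a vertex with $d$ free neighbors passes the role of the missing vertex to its own choice with probability only $1/(d+1)$. So a payment of $\delta/(d+1)$ per step gives the victim $\delta$ in expectation. The payer can afford this, because while its partner is free it chooses that partner with probability $1/d$. This allows a compensation of $\delta=0.215$, more than half the share of an acting vertex.

To use the observation we do not fix the randomness of the other vertices. We follow the Markov chain of free sets and prove one convex inequality between the expected gain of a pair and the gains that its two members are guaranteed on their own.

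\subsection{Other Related Works}

On bipartite graphs \ranking is $0.696$-approximate~\cite{MY}, so Theorem~\ref{thm:bip} places it well ahead of \mrg there. For edge-weighted bipartite graphs, Huang, Sun, Wu and Zhao~\cite{HSWZ} obtained $0.659$, and Peng and Tang~\cite{PT} obtained $0.698$. The fact that removing one vertex cannot take two options away from another vertex also underlies the notion of a \emph{backup} in~\cite{DRSY,DY}.

\section{Preliminaries}

We write $x\sim y$ for adjacency, $S+x$ and $S-x$ for adding and removing a vertex, and $t_+=\max\{t,0\}$. We fix a maximum matching $M^*$ and denote the output by $M$. When a vertex acts and chooses a neighbor, it is \emph{active} and the neighbor is \emph{passive}. Summing over $M^*$ gives the following.

\begin{lemma}[Gain Sharing~\cite{TWZ}]\label{lem:dual}
If nonnegative random gains $\alpha_x$ satisfy $\sum_x\alpha_x=|M|$, and $\E[\alpha_u+\alpha_v]\ge r$ for all $(u,v)\in M^*$, then $\E|M|\ge r|M^*|$.
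\end{lemma}

We generate the decision order by independent uniform \emph{decision times} $y_x\in[0,1]$. The next lemma restates the standard alternating path property. It also holds if some vertices never act.

\begin{lemma}[One-Vertex Difference]\label{lem:alt}
Fix the decision times and the preferences, and compare the runs on $G$ and on $G-v$. At all times their free sets differ in exactly one vertex. Hence the sizes of their matchings differ by at most one. If $G$ is bipartite, this vertex is either on the side of $v$ and free only in the run on $G$, or on the other side and free only in the run on $G-v$.
\end{lemma}
\begin{proof}
Let the two free sets be $S$ and $S+x$. The difference changes only if $x$ becomes matched. If $x$ chooses $y$, the new extra vertex is $y$, in the other run. If $w$ chooses $x$ in one run and $y$ in the other, the new extra vertex is $y$, in the same run as $x$. If $w$ chooses $x$ and has no other free neighbor, the new extra vertex is $w$, in the other run. So the extra vertex changes run exactly when it changes side.
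\end{proof}

A vertex that is still free after acting has no free neighbors. Therefore \mrg can also be run without memory, as in~\cite{ADFS}: draw a uniform free vertex, match it to a uniform free neighbor if it has one, and repeat. Let $F$ be the expectation of a quantity determined by the sequence of matches when this process starts from a set $R$. Write $F|_w$ for its expectation given that $w\in R$ is drawn first, and put $F|_w=F$ for $w\notin R$. Then
\begin{equation}\label{eq:first}
\sum_{w}\big(F|_w-F\big)=0 .
\end{equation}
The notation and the identity extend to linear combinations of such expectations and of constants, even if the starting sets differ.

\section{Bipartite Graphs}\label{sec:bip}

\paragraph{Gain Sharing.} As in~\cite{TWZ}, an edge matched at time $t$ gives $g(t)$ to its active endpoint and $1-g(t)$ to its passive endpoint. For a continuous function $g$ put
\[
A(t)=\int_0^t g(y)\,dy,\qquad B(t)=A(t)+(1-t)(1-g(t)).
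\]

\paragraph{Model Pairs.} Let $0\le\tau\le\theta\le1$. A model pair $(u,v)$ with these parameters has independent uniform decision times and follows these rules. If $v$ acts before time $\tau$, it chooses a vertex outside the pair; after $\tau$ it chooses $u$ if $u$ is free. If $u$ is free and acts before time $\theta$, it chooses an outside vertex. In an \emph{asymmetric} pair, an outside vertex chooses $u$ at time $\theta$ if $u$ is still free. In a \emph{symmetric} pair, $u$ chooses $v$ if it acts after $\theta$ and $v$ is free. There are no other matches.

The expected number of outside choices that the pair makes per unit time is
\[
\omega(t)=2\ \text{ on }[0,\tau],\qquad \omega(t)=1-t+\tau\ \text{ on }(\tau,\theta],\qquad \omega(t)=0\ \text{ afterwards}.
\]
The edge $uv$ is matched with probability $\int_\tau^\theta(1-t)\,dt$, plus $(1-\theta)^2$ for a symmetric pair. In an asymmetric pair, $u$ is chosen at time $\theta$ with probability $(1-\theta)(1-\theta+\tau)$. Integrating $\omega g$ by parts, we find that the expected gains of the two kinds are
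\begin{align*}
\La(\theta,\tau)&=(1-\theta+\tau)B(\theta)+A(\tau)+\int_\tau^\theta\big(1-t+A(t)\big)\,dt,\\
\Ls(\theta,\tau)&=(1-\theta+\tau)A(\theta)+(1-\theta)^2+A(\tau)+\int_\tau^\theta\big(1-t+A(t)\big)\,dt .
\end{align*}

For a real number $r$, consider the requirement that $\min_{\tau\le\theta}\La(\theta,\tau)=r$ for all $\theta\in[0,1)$. It is equivalent to
\begin{equation}\label{eq:volterra}
B(\theta)=\max_{0\le\tau\le\theta}\Phi(\theta,\tau),\qquad
\Phi(\theta,\tau)=\frac{r-A(\tau)-\int_\tau^\theta(1-t+A(t))\,dt}{1-\theta+\tau}.
\end{equation}
This expresses $g(\theta)=1-(B(\theta)-A(\theta))/(1-\theta)$ through the values of $A$ on $[0,\theta]$. For $\theta\le T<1$, replacing $g$ by $\tilde g$ changes this expression by at most $C_T\int_0^\theta|g-\tilde g|$. So Picard iteration gives a unique continuous solution $g_r:[0,1)\to\mathbb R$.

\begin{definition}\label{def:gamma}
Call $r$ \emph{hard} if, with $g=g_r$, we have $\Ls(\theta,\tau)\le r$ for some $0\le\tau\le\theta<1$. Let $\Gamma$ be the infimum of the hard numbers.
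\end{definition}

\subsection{Lower Bound for \rdo}

The first lemma uses the two cases and the thresholds of~\cite[Section 3]{TWZ}. We include a proof because we need it under a different condition on $g$.

\begin{lemma}\label{lem:pair}
Suppose that $g:[0,1)\to[0,1/2]$ is continuous, $B$ is non-increasing, and $\La(\theta,\tau),\Ls(\theta,\tau)\ge r$ for all $0\le\tau\le\theta<1$. Then \rdo is $r$-approximate on bipartite graphs.
\end{lemma}
\begin{proof}
Fix $(u,v)\in M^*$ and all other decision times. Given also $y_v$, consider the run in which $u$ never acts. If $u$ is chosen at time $t$ in this run, its expected gain over $y_u$ is $B(t)$. If it is never chosen and has a free neighbor exactly until time $t\le1$, its expected gain is $A(t)$. Now $A$ is non-decreasing, $B$ is non-increasing, and they have the same limit at $1$. So the expected gain is at least $B(t)$ if $u$ is chosen by time $t$, and at least $A(t)$ if some neighbor of $u$ is free until time $t$. By Lemma~\ref{lem:alt}, if one of these conditions holds in $G-v$, then it holds in $G$ for every $y_v$. The same is true with $u$ and $v$ exchanged.

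Consider the run in which neither $u$ nor $v$ acts. Until one of them is chosen, it agrees with the corresponding runs on $G-u$ and $G-v$. Below we use the identity $B(t)=1-t-\frac{d}{dt}\big((1-t)A(t)\big)$.

\emph{Symmetric case: neither is chosen.} Let $\tau$ be the time from which $u$ is the favorite free neighbor of $v$, and let $\theta$ be the time from which $v$ is the favorite free neighbor of $u$. A time that does not exist is taken to be $1$. We may assume $\tau\le\theta$. Then $u$ has a free neighbor in $G-v$ until $\theta$, and $v$ has one in $G-u$ until $\tau$. Also, if $v$ does not act, then $u$ is free until $y_u$. Hence
\[
\E[\alpha_u]\ge\tau A(\theta)+\int_\tau^1B,\qquad
\E[\alpha_v]\ge\tau A(\tau)+\int_\tau^\theta A+\int_\theta^1B .
\]
The sum is $\Ls(\theta,\tau)$, which is at least $r$ (by continuity if $\theta=1$).

\emph{Asymmetric case: one is chosen.} Say $u$ is chosen first, at time $\theta<1$. This also happens in $G-v$. Let $\tau$ be the time from which $u$ is the favorite free neighbor of $v$, with $\tau=\theta$ if this does not occur before $\theta$. Then $v$ has a free neighbor in $G-u$ until $\tau$. If $v$ does not act, then $u$ is free until $\min\{y_u,\theta\}$. Hence
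\[
\E[\alpha_u]\ge(1-\theta+\tau)B(\theta)+\int_\tau^\theta B,\qquad
\E[\alpha_v]\ge\tau A(\tau)+\int_\tau^\theta A+(1-\theta)A(\theta).
\]
The sum is $\La(\theta,\tau)\ge r$. Lemma~\ref{lem:dual} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:lower}
If $r\le31/48$ is not hard, then \rdo is $r$-approximate on bipartite graphs.
\end{lemma}
\begin{proof}
We may assume $r>1/2$. Let $g=g_r$, so that $g(0)=1-r\in(0,1/2)$. Since $\Phi$ is continuously differentiable, \eqref{eq:volterra} shows that $B$ is locally Lipschitz, and hence so is $g$. Let $B$ be differentiable at $\theta>0$, and let $\tau$ attain the maximum in~\eqref{eq:volterra}. If $\tau<\theta$, then $\Phi(\cdot,\tau)$ touches $B$ from below at $\theta$, so
\[
B'(\theta)=\partial_\theta\Phi(\theta,\tau)=-\frac{1-\theta}{1-\theta+\tau}\,g(\theta).
\]
If $\tau=\theta$, then $t\mapsto\Phi(t,t)=r-A(t)$ touches $B$ from below, so $B'(\theta)=-g(\theta)$. As $B'=2g-1-(1-t)g'$, almost everywhere we have
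\begin{equation}\label{eq:ode}
B'=-\lambda g\quad\text{and}\quad(1-t)g'=(2+\lambda)g-1\qquad\text{for some }\lambda=\lambda(t)\in[0,1].
\end{equation}

Suppose that $g$ reaches $0$. By~\eqref{eq:ode} it then stays nonpositive, and $(1-t)^2(1/2-g)$ is non-decreasing from then on. So $\Ls(\theta,\theta)=2A(\theta)+(1-\theta)^2\to-\infty$ as $\theta\to1$, and $r$ is hard. Hence $g>0$, and $B$ is non-increasing. If $g<1/2$ throughout, Lemma~\ref{lem:pair} applies.

Otherwise let $T$ be the first time with $g(T)=1/2$, and redefine $g=1/2$ on $[T,1)$. Then $B$ is constant there. It remains to check that $\La,\Ls\ge r$ for $\theta\ge T$. Put $x=1-\theta$ and $\theta_0=\max\{T,\tau\}$. Direct calculation gives
\begin{align}
\La(\theta,\tau)&=\La(\theta_0,\tau)+\tfrac14\big((1-\theta_0)^2-x^2\big),\label{eq:capa}\\
\Ls(\theta,\tau)&=\La(\theta_0,\tau)+\tfrac14\big((1-\theta_0)^2-\tau^2+(x-\tau)^2\big).\label{eq:caps}
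\end{align}
Since $\La(t,t)=A(t)+B(t)$ increases on $[T,1)$, we have $\La(\theta_0,\tau)\ge r$. So $\La\ge r$ by~\eqref{eq:capa}.

For $\Ls$, first let $\tau\le T$. If $\tau\le1-T$, then~\eqref{eq:caps} is at least $r$. If $\tau>1-T$, then $x<\tau$, and~\eqref{eq:caps} is smallest at $\theta=T$, where it exceeds $r$ because $r$ is not hard.

Now let $\tau>T$. Then~\eqref{eq:caps} equals $\Ls(m,m)=2A(m)+(1-m)^2$ with $m=(\theta+\tau)/2$. Over $m\ge T$ this is smallest at $m=\max\{T,1/2\}$. If $T\ge1/2$ we are done. If $T<1/2$, then $g(1/2)=1/2$. The modified function still satisfies $(1-t)g'\le3g-1$, so $(1-t)^3(g-1/3)$ is non-increasing. Therefore $g(t)\ge\frac13+\frac1{48}(1-t)^{-3}$ on $[0,1/2]$, and $2A(1/2)+1/4\ge31/48\ge r$.
\end{proof}

\subsection{Upper Bound for \mrg}

\begin{lemma}[Realization]\label{lem:upper}
Let $0\le\sigma\le T<1$, and let $g:[0,T]\to\mathbb R$ be continuous. Suppose that $\Ls(T,\sigma)\le r$, and that $\min_{\tau\le\theta}\La(\theta,\tau)\le r$ for all $\theta\in[0,T]$. Then the ratio of \mrg on bipartite graphs is at most $r$.
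\end{lemma}
\begin{proof}
If $T=0$ then $r\ge1$, so assume $T>0$. We use parameters $n,\eps,N$. At the end we let $N\to\infty$, then $\eps\to0$, and then $n\to\infty$.

\emph{Types and masses.} Let $t_i=iT/n$, and call $(t_{i-1},t_i]$ \emph{window} $i$. For $j\le n$, type $j$ is the asymmetric model pair with parameters $(t_j,\tau_j)$, where $\tau_j$ is a minimizer of $\La(t_j,\cdot)$ rounded down to a grid point. Type $n+1$ is the symmetric pair with parameters $(T,\tau_{n+1})$, where $\tau_{n+1}$ is $\sigma$ rounded down. By uniform continuity, the expected gain $L_j$ of every type is at most $r+o_n(1)$.

Let $q_j$ be the probability that type $j$ matches $u$ with $v$. Let $a_{ji}\le2/n$ be its expected number of outside choices in window $i$, which is zero if $j<i$. For $i\le n$, let $b_i=(1-t_i)(1-t_i+\tau_i)\ge(1-T)^2$ be the probability that $u$ is chosen at time $t_i$ in type $i$. Put $m_{n+1}=1$, and define $m_n,\dots,m_1$ in this order by
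\begin{equation}\label{eq:flow}
m_ib_i=\Big(1+\frac1n\Big)\sum_{j\ge i}m_ja_{ji}.
\end{equation}
For large $n$ we have $b_i>(1+1/n)a_{ii}$, and $a_{n+1,i}>0$, so all masses are positive. Let $m=\sum_jm_j$. In the sum $\sum_jm_jL_j$, outside choices in window $i$ have weight $g(t_i)+o_n(1)$, and the term $m_ib_i$ has weight $1-g(t_i)$. Since $\sum_{i,j}m_ja_{ji}\le2m$, equation~\eqref{eq:flow} gives
\begin{equation}\label{eq:value}
\sum_jm_jq_j+\sum_{i\le n}m_ib_i=\sum_jm_jL_j+o_n(1)\,m\le(r+o_n(1))\,m .
\end{equation}

\emph{The graph.} For each type $j$ take $2\lceil m_jN\rceil$ disjoint edges $uv$, half with $u$ on the left and half with $u$ on the right. They form a perfect matching. For $i\le n$, let $U_i$ be the set of $u$-vertices of type $i$. The \emph{clients} of window $i$ are the $u$-vertices of types $j\ge i$ and the $v$-vertices of types $j$ with $\tau_j\ge t_i$. Join each vertex of $U_i$ to each client of window $i$ on the opposite side independently, with probability $\eps^{2i-1}$ if the client is in $U_i$ and $\eps^{2i}$ otherwise. No two vertices are considered together for more than one $i$.

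Group the vertices into classes by type, role and side. By Chernoff's inequality and a union bound, we can fix an outcome in which, for all subsets $X,Y$ of any two classes, the number of edges between $X$ and $Y$ is within $o(N^2)$ of its expectation. In the rest of the proof, $o(\cdot)$ refers to $N\to\infty$, and constants in $O(\cdot)$ may depend on $n$ but not on $\eps$ or $N$.

Let $c=\min_ia_{n+1,i}/(2n)$. Suppose that $U_1,\dots,U_{i-1}$ have no free vertices, and that
\begin{equation}\label{eq:stock}
U_i\text{ has at least }cN\text{ free vertices on each side.}
\end{equation}
For a client of window $i$, the edge density to $U_i$ exceeds the density to every other remaining class by a factor of at least $1/\eps$. So all but $o(N)$ free clients have free neighbors in $U_i$, and these make up a $1-O(\eps)$ fraction of their free neighbors.

\emph{A run with deletions.} Run \mrg with two changes. At time $t_i$, delete the free vertices of $U_i$. Call it an \emph{error} if a free client of window $i$ acts in window $i$ and does not choose a vertex of $U_i$. After an error, delete the free vertices of the at most two pairs involved. By Lemma~\ref{lem:alt}, each deletion changes the final number of edges by at most one. So the output of the unchanged algorithm has size at most the number of matches plus the number of deletions in this run.

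A free vertex that is not a client of the current window has no free neighbor except possibly its partner. The same holds for all vertices after time $T$. Hence a pair not involved in an error behaves as its model pair does with the same decision times, with one exception: a vertex of $U_i$ may be chosen during window $i$, and is otherwise deleted at its end if it is free.

Stop the run if~\eqref{eq:stock} fails during some window $i$, before the deletion at its end. Until time $T$, a vertex that has not yet acted does so at rate at most $1/(1-T)$. So the expected number of errors up to the stop is $O(\eps N)+o(N)$. By the law of large numbers for the decision times, with probability $1-o(1)$ each side of $U_i$ has at least
\[
N\Big(m_ib_i-\sum_jm_ja_{ji}\Big)-o(N)-O(\#\text{errors})\ \ge\ 2cN-o(N)-O(\#\text{errors})
\]
free vertices throughout window $i$. By Markov's inequality, the run stops with probability $O(\eps)+o(1)$.

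Suppose it does not stop, and ignore the $O(1)$ matches and deletions due to each error. Each match made by a client in window $i$, and each deletion at time $t_i$, removes a vertex of $U_i$ that was free at time $t_{i-1}$. In expectation there are at most $2Nm_i(b_i+2/n)+o(N)$ such vertices. Every other match joins two partners that the model pair also joins. Therefore
\[
\frac{\E|M|}{2N}\le\sum_jm_jq_j+\sum_{i\le n}m_ib_i+\frac{2m}{n}+O(\eps)+o(1).
\]
Since $|M^*|\ge2mN$, the lemma follows from~\eqref{eq:value}.
\end{proof}

\begin{remark}
The function $g(t)=\frac13+\frac1{48}(1-t)^{-3}$ satisfies $\La(\theta,0)=\Ls(\frac12,\frac12)=\frac{31}{48}$ for all $\theta$. This already bounds the ratio of \mrg by $31/48=0.6458\ldots$. The resulting graph is a version of the \textsf{Double-Bomb} graph of~\cite{TWZ}, which builds on~\cite{CCWZ}, and the value agrees with the experiments for \rdo in~\cite{TWZ}. Appendix~\ref{app:num} takes $\tau=\theta/2$ and obtains $0.64$.
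\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Let $r_1\le r_2$ be the ratios of \rdo and \mrg on bipartite graphs. By Appendix~\ref{app:num}, $r_2\le0.64<31/48$. By Lemma~\ref{lem:lower}, every $r\in(r_1,31/48]$ is hard, so $\Gamma\le r_1$. By Lemma~\ref{lem:upper} with $g=g_r$, every hard $r$ is at least $r_2$, so $r_2\le\Gamma$. Thus $r_1=r_2=\Gamma$. Finally, $r_1\ge0.639$ is~\cite[Theorem 1.1]{TWZ}.
\end{proof}

\section{General Graphs}\label{sec:gen}

In this section we use the memoryless form of \mrg and the constants
\[
g=0.394,\qquad\delta=0.215,\qquad\xi=0.033,\qquad\beta=0.274 .
\]
For $R\subseteq V$, let $\mu_R(x,y)$ be the probability that \mrg on $G[R]$ matches $x$ with $y$.

\paragraph{Gain Sharing.} Suppose that the free set is $R$, and that a vertex $w$ with $d$ free neighbors chooses $z$.
\begin{itemize}
\item The vertex $w$ receives $g$, and $z$ receives $1-g$.
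\item The vertex $w$ pays each $x\in R-w-z$ the \emph{compensation} $\dfrac{\delta}{d+1}\,\mu_{R-w}(z,x)$.
\end{itemize}
As in~\cite{TWZ}, the compensation goes to the vertex that would be matched with $z$ if $w$ were absent. Here that vertex need not be the partner of $z$, and the amount depends on the degree of $w$.

The vertex $w$ keeps at least $\rho(d):=g-\delta/(d+1)$. So the gains are nonnegative and sum to $|M|$. Every matched vertex gains at least $\rho(1)=0.2865>\delta$.

\paragraph{General Framework.} Fix $(u,v)\in M^*$, and let $W=V-u-v$. For $S\subseteq W$ define:
\begin{itemize}
\item $P(S)$, the expected total gain of $u$ and $v$ in the process started from $S+u+v$;
\item $f(S)$, the expected gain of $u$ in the process started from $S+u$;
\item $\pi_z(S)=\mu_{S+u}(u,z)$, and $\pi(S)=\sum_z\pi_z(S)$, the probability that $u$ is matched in that process.
\end{itemize}
Note that $f(S)\ge\delta\pi(S)$. Our goal is $P(W)\ge1-g$.

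\begin{definition}[Guaranteed Gain]
The \emph{guaranteed gain} of $u$ at $S$ is
\[
\varphi(S)=\min\Big\{2\delta,\ \ f(S),\ \ \min_{z\in S}\big(f(S-z)+\delta\pi_z(S)\big),\ \ \min_{x\in W\setminus S}\big(f(S+x)+\xi\big)\Big\}.
\]
\end{definition}

In words, an adversary may remove or add one vertex. If it removes $z$, then $u$ is credited $\delta$ times the probability that it would have been matched with $z$. We have $0\le\varphi\le2\delta$, and $\varphi(S)=0$ if $u$ has no neighbor in $S$. When both partners are involved, we write $f^u,\pi^u,\varphi^u$ and $f^v,\pi^v,\varphi^v$.

\subsection{One Step for a Single Vertex}

Fix $S\subseteq W$, and let $a$ be the number of neighbors of $u$ in $S$. Put
\[
\ell(0)=0,\qquad\ell(1)=0.196,\qquad\ell(a)=\rho(a)-0.042\quad(a\ge2).
\]
Then $\ell(a)\le\rho(a)-0.042$ for all $a\ge1$. For $d\ge1$ let $\kappa_d=1-\sqrt{d/(d+1)}$. These numbers satisfy
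\begin{equation}\label{eq:kappa}
2\kappa_d-\kappa_d^2=\frac1{d+1},\qquad\kappa_d\le\frac1{2d+1}\le\frac1{d+2},\qquad\kappa_d\le1-\frac1{\sqrt2}.
\end{equation}
Let $w\in S$ have $d$ neighbors in $S$. If $d\ge1$, let $\bar\varphi_w$ be the average of $\varphi(S-w-y)$ over these neighbors $y$. If $d=0$, let $\bar\varphi_w=\varphi(S)$. Define
\[
T_w=\begin{cases}
\bar\varphi_w & \text{if }w\not\sim u,\\
\bar\varphi_w+\kappa_d(2\delta-\bar\varphi_w) & \text{if }w\sim u\text{ and }d\ge1,\\
\delta\big(1+\pi(S-w)\big) & \text{if }w\sim u\text{ and }d=0.
\end{cases}
\]
The next lemma says that $\varphi$ obeys a one-sided version of~\eqref{eq:first}, in which a step of $u$ is worth $\ell(a)$ and a step of $w$ is worth $T_w$.

\begin{lemma}[Single Vertex]\label{lem:single}
If $\varphi(S)<2\delta$, then
$\ \big(\ell(a)-\varphi(S)\big)+\sum_{w\in S}\big(T_w-\varphi(S)\big)\le0$.
\end{lemma}
\begin{proof}
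If $a=0$ all terms vanish, so let $a\ge1$. Let $Q$ be an expression that attains the minimum defining $\varphi(S)$. We apply~\eqref{eq:first} to $Q$ and bound each $Q|_w$ from below.

For a vertex $w\in S$ under discussion, $d$ is its degree in $G[S]$, and $i\in\{0,1\}$ indicates whether $w\sim u$. Let
\[
Y_w=\frac{i(1-g)+d\,\bar\varphi_w}{d+i},
\]
with $Y_w=\varphi(S)$ if $d+i=0$. Since $1-g\ge2\delta$, \eqref{eq:kappa} gives $Y_w\ge T_w$. Also, for every neighbor $y\in S$ of $w$, the set $S-w$ is obtained from $S-w-y$ by adding a vertex. Hence
\begin{equation}\label{eq:flip}
f(S-w)+\xi\ge\bar\varphi_w\qquad\text{if }d\ge1.
\end{equation}

\medskip\noindent\textbf{Case 1: $Q=f(S)$.} Here $Q|_u\ge\rho(a)\ge\ell(a)$ and $Q|_w\ge Y_w$ for all $w\in S$, which proves the claim.

\medskip\noindent\textbf{Case 2: $Q=f(S-z)+\delta\pi_z(S)$.} We first show that $Q|_w\ge Y_w$ for all $w\in S-z$. If $w\not\sim z$, then $w$ has the same neighbors in the two processes. If it has none, $Q|_w=Q$. Otherwise the choice of $u$ gives $1-g$, and the choice of $y\in S$ gives at least $f(S-w-y-z)+\delta\pi_z(S-w-y)\ge\varphi(S-w-y)$.

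Now let $w\sim z$, and let $m=d-1+i$ be its degree in $S-z+u$. If $m=0$, then $Q|_w=f(S-z)=f(S-z-w)\ge\varphi(S-w-z)=Y_w$. If $m\ge1$, then $u$ receives compensation when $w$ chooses a vertex of $S-z$. Let $y$ range over the neighbors of $w$ in $S-z$, and put $f_y=f(S-w-y-z)$. Then
\[
Q|_w=\frac1m\Big[i(1-g)+\sum_y\Big(f_y+\frac{\delta}{m+1}\pi_y(S-w-z)\Big)\Big]+\frac{\delta}{m+1}\sum_y\pi_z(S-w-y).
\]
Using $\frac1m=\frac1{m+1}+\frac1{m(m+1)}$, we regroup this as
\begin{align*}
Q|_w={}&\frac1{m+1}\Big[i(1-g)+\sum_y\big(f_y+\delta\pi_z(S-w-y)\big)\Big]\\
&+\frac1{m(m+1)}\Big[i(1-g)+\sum_y\big(f_y+\delta\pi_y(S-w-z)\big)\Big].
\end{align*}
In the first bracket, the term of $y$ is at least $\varphi(S-w-y)$. The second bracket consists of $m$ terms, each at least $\varphi(S-w-z)$. As $m+1=d+i$, we get $Q|_w\ge Y_w$. This is the step for which the compensation rule is designed.

It remains to show that $Q|_u+Q|_z\ge\ell(a)+T_z$. Let $d$ and $i$ now refer to $z$. We have $Q|_z=f(S-z)+\delta i/(d+1)$. If $d=0$, then $Q|_z\ge T_z$: for $i=0$ both sides equal $Q$, and for $i=1$ we use $f\ge\delta\pi$. If $d\ge1$, then $f(S-z)\ge(\bar\varphi_z-\xi)_+$ by~\eqref{eq:flip}. For $i=0$ this gives $T_z-Q|_z\le\xi$. For $i=1$, \eqref{eq:kappa} gives
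\begin{equation}\label{eq:ghost}
T_z-Q|_z\le(1-\kappa_d)\bar\varphi_z-(\bar\varphi_z-\xi)_++\delta\kappa_d^2\le(1-\kappa_d)\xi+\delta\kappa_d^2 .
\end{equation}
The last expression is convex in $\kappa_d$. It equals $0.033$ at $0$ and is less than $0.0418$ at $1-1/\sqrt2$. So $Q|_z\ge T_z-0.042$ in all cases.

If $z\not\sim u$, then $Q|_u\ge\rho(a)$. If $z\sim u$ and $a\ge2$, then $Q|_u\ge\rho(a-1)+\delta/a=g$. Both values are at least $\ell(a)+0.042$, as required. Finally, let $z$ be the only neighbor of $u$ in $S$. Then $Q|_u=\delta=\ell(1)+0.019$. If $d=0$ we are done. If $d\ge1$, then $\bar\varphi_z=0$, and~\eqref{eq:ghost} gives $T_z-Q|_z\le\delta\kappa_1^2<0.019$.

\medskip\noindent\textbf{Case 3: $Q=f(S+x)+\xi$.} Let $m$ be the number of neighbors of $x$ in $S+u$. Then $m\ge1$, since otherwise $Q=f(S)+\xi$ would not be minimal. If $x$ chooses $u$, then $u$ gains $1-g\ge\varphi(S)$. If $x$ chooses $y\in S$, the expected gain of $u$ is
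\[
f(S-y)+\frac{\delta}{m+1}\pi_y(S)\ge\varphi(S)-\frac{m\delta}{m+1}\pi_y(S).
\]
Averaging over the $m$ choices and using $\pi(S)\le1$, we get $Q|_x\ge\varphi(S)+\xi-\delta/2$. Also $Q|_u\ge\rho(a)+\xi$. Hence
\[
Q|_u+(Q|_x-Q)\ge\rho(a)+2\xi-\delta/2=\rho(a)-0.0415\ge\ell(a).
\]
It remains to show that $Q|_w\ge T_w$ for $w\in S$. If $w\not\sim x$, then $Q|_w\ge Y_w$ by the definition of $\varphi$. Let $w\sim x$. The choice of $x$ leaves the set $S-w$, and there are three possibilities.
\begin{itemize}
\item If $d\ge1$, then $Q|_w\ge\dfrac{i(1-g)+(d+1)\bar\varphi_w}{d+1+i}\ge T_w$, by~\eqref{eq:flip} and $\kappa_d\le1/(d+2)$.
\item If $d=0$ and $i=0$, then $Q|_w\ge f(S-w)=f(S)\ge T_w$.
\item If $d=0$ and $i=1$, then $Q|_w\ge\xi+\frac12\big(1-g+\delta\pi(S-w)\big)\ge T_w$, because $\xi+\frac{1-g}2=0.336\ge\frac32\delta$.\qedhere
\end{itemize}
\end{proof}

\begin{corollary}\label{cor:pi}
For every $S\subseteq W$ we have $\varphi(S)\ge0.196\,\pi(S)$.
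\end{corollary}
\begin{proof}
Let $S$ minimize $\varphi-0.196\pi$, and suppose that the minimum $\Delta$ is negative. Then $\varphi(S)<2\delta$ and $a\ge1$, so $\ell(a)\ge0.196=0.196\,\pi|_u$. We claim that $T_w\ge0.196\,\pi|_w+\Delta$ for all $w\in S$. For $w\not\sim u$ this follows from the choice of $S$. For $w\sim u$ with $d=0$ it follows from $T_w\ge\delta$. In the remaining case let $\bar\pi_w$ be the average of $\pi(S-w-y)$. Since $2\kappa_d\ge\frac1{d+1}$ and $1-\kappa_d\ge\frac d{d+1}$,
\[
T_w\ge2\delta\kappa_d+(1-\kappa_d)\,0.196\,\bar\pi_w+\Delta\ge0.196\,\frac{1+d\bar\pi_w}{d+1}+\Delta=0.196\,\pi|_w+\Delta .
\]
Subtract $0.196$ times the identity~\eqref{eq:first} for $\pi(S)$ from Lemma~\ref{lem:single}. The result is $-\Delta\le0$, a contradiction.
\end{proof}

\subsection{One Step for the Pair}

We need two consequences of the uniform preferences and of the edge $uv$.

\begin{lemma}\label{lem:couple}
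For every $S\subseteq W$,
\[
\mu_{S+u+v}(u,v)\ge1-\pi^u(S)-\pi^v(S)\qquad\text{and}\qquad\sum_{y\in S:\,y\sim u}\pi^v_y(S)\le\pi^u(S).
\]
\end{lemma}
\begin{proof}
Run \mrg on $S+u+v$, $S+u$ and $S+v$ with the same decision times and preferences. In the first run, at least one of $u,v$ is matched. If the first to be matched is matched into $S$, then the same happens in the run without its partner. This proves the first bound.

For the second, couple the runs on $S+u$ and $S+v$ by giving $u$ the decision time of $v$ and the position of $v$ in every preference order. Suppose that $v$ is matched with some $y\sim u$ at time $t$, and that $u$ is free in its own run until then. The two runs agree on $S$ before time $t$. If $v$ is active, then $u$ acts at time $t$ and has the free neighbor $y$. If $y$ is active, then it chooses $u$ in the other run. In both cases $u$ is matched.
\end{proof}

We now state the main inequality. Define the convex function
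\[
h(s)=1-g+\frac{(2\delta-s)_+^2}{2\beta}.
\]

\begin{lemma}[Pair Inequality]\label{lem:main}
For every $S\subseteq W$ we have $P(S)\ge h\big(\varphi^u(S)+\varphi^v(S)\big)$.
\end{lemma}

To prove it, let $S$ minimize $P-h(\varphi^u+\varphi^v)$, and suppose that the minimum $\Delta$ is negative. Let $a$ and $b$ be the numbers of neighbors of $u$ and $v$ in $S$. Put
\[
s=\varphi^u(S)+\varphi^v(S),\qquad k=-h'(s)=\frac{(2\delta-s)_+}{\beta},\qquad\Lambda=h(s)+ks=1-g+2\delta k-\frac{\beta k^2}2 .
\]
By convexity, $h(t)+kt\ge\Lambda$ for all $t$. We treat the steps of the other vertices first, and then those of the partners.

\begin{lemma}\label{lem:others}
For every $w\in S$ we have $P|_w+k(T^u_w+T^v_w)\ge\Lambda+\Delta$.
\end{lemma}
\begin{proof}
Let $w$ have $d$ neighbors in $S$ and $j\in\{0,1,2\}$ neighbors among $u,v$.

Suppose $d\ge1$, and put $e=(2\delta-\bar\varphi^u_w-\bar\varphi^v_w)_+$. If $w$ chooses $u$ or $v$, the pair gains at least $1-g$. For the other choices we use the minimality of $\Delta$ and Jensen's inequality. This gives
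\[
P|_w\ge1-g+\frac d{d+j}\cdot\frac{e^2}{2\beta}+\Delta .
\]
On the other hand, $T^u_w+T^v_w\ge\bar\varphi^u_w+\bar\varphi^v_w+j\kappa_de$, and
\[
0\le1-j\kappa_d\le\Big(\frac d{d+1}\Big)^{j/2}\le\sqrt{\frac d{d+j}} .
\]
Hence $P|_w\ge h(T^u_w+T^v_w)+\Delta$, and the claim follows by convexity.

Suppose $d=0$. If $j=0$, the claim holds with equality. If $j=2$, then $P|_w\ge1-g$ and $T^u_w+T^v_w\ge2\delta$, which suffices. Let $j=1$, say $w\sim u$, and put $q=\pi^u(S-w)$. Then $w$ chooses $u$ and pays $\frac\delta2\mu_{S-w+u+v}(u,v)$ to $v$. Afterwards $v$ gains at least $\delta\pi^v(S-w)$ in expectation. By Lemma~\ref{lem:couple},
\[
P|_w+k(T^u_w+T^v_w)\ge1-g+\frac\delta2(1-q)+k\delta(1+q).
\]
The right side is linear in $q\in[0,1]$. At $q=1$ it is at least $\Lambda$. At $q=0$ it exceeds $\Lambda$ by $\frac\delta2-\delta k+\frac\beta2k^2\ge\frac\delta2(1-k)^2\ge0$.
\end{proof}

\begin{lemma}\label{lem:partners}
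We have $P|_u+P|_v+k\big(\ell(a)+\ell(b)-s\big)\ge2h(s)$.
\end{lemma}
\begin{proof}
The vertex $u$ has $a+1$ free neighbors. Put $p=\delta/(a+2)$ and $q=\pi^v(S)$. If $u$ chooses $v$, the pair gains $1-pq$. If $u$ chooses $y\in S$, the expected gain of the pair is at least
\[
g-p+p\,\pi^v_y(S)+f^v(S-y)\ge g-p+\varphi^v(S)-(\delta-p)\pi^v_y(S).
\]
By Lemma~\ref{lem:couple} and Corollary~\ref{cor:pi},
\[
(\delta-p)\sum_{y\in S:\,y\sim u}\pi^v_y(S)\le(\delta-p)\pi^u(S)\le\varphi^u(S)+(0.019-p)_+ .
\]
Averaging over the choices of $u$ gives
\[
P|_u\ge g+\varphi^v(S)+D_u,\qquad D_u=\frac{1-g-s-p(a+q)-(0.019-p)_+}{a+1}.
\]
Define $D_v$ symmetrically. It suffices to prove that
\begin{equation}\label{eq:goal}
\Big[2g+s+k(2g-s)-2h(s)\Big]+\Big[D_u-k(g-\ell(a))\Big]+\Big[D_v-k(g-\ell(b))\Big]\ge0 .
\end{equation}

Suppose first that $s\le2\delta$. Then $s=0.43-0.274k$ and $1-g-s=0.176+0.274k$. The first bracket equals
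\[
(4g+2\delta-2)+(2g-2\delta-\beta)k=0.006+0.084k .
\]
We give half of it to each partner. By symmetry, it is enough to show that
\[
Z:=0.003+0.042k+D_u-k(g-\ell(a))\ge0 .
\]
Corollary~\ref{cor:pi} gives $s\ge0.196q$, and so $k\le1.57-0.715q$.
\begin{itemize}
\item If $a=0$, then $Z=0.179-0.078k-0.1075q\ge0.056-0.052q>0$.
\item If $a=1$, then $Z=0.091-0.019k-\frac\delta6(1+q)\ge0.025-0.023q>0$.
\item If $a\ge2$, then $g-\ell(a)=0.042+\delta/(a+1)$. So the coefficient of $k$ in $(a+1)Z$ is $\beta-\delta>0$. Put $n=a+2$. Then $p(a+q)\le\delta-\delta/n$, and
\[
(a+1)Z\ge\min\Big\{0.003n+\frac{0.215}n-0.042,\ \ 0.003n+\frac{0.43}n-0.061\Big\}.
\]
This is positive, since $2\sqrt{0.003\cdot0.215}>0.05$ and $2\sqrt{0.003\cdot0.43}>0.07$.
\end{itemize}

Now suppose that $s>2\delta$, so $k=0$. Both guaranteed gains are then positive, so $a,b\ge1$. The estimates above at $s=2\delta$ and $k=0$ hold for every $q\in[0,1]$. Relative to that point, the first bracket of~\eqref{eq:goal} grows by $s-2\delta$, while each of $D_u,D_v$ drops by at most $(s-2\delta)/2$. So~\eqref{eq:goal} holds again.
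\end{proof}

\subsection{Lower Bounding the Approximation Ratio}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take the identity~\eqref{eq:first} for $P(S)$, and add $k$ times the inequalities of Lemma~\ref{lem:single} for $u$ and for $v$. That lemma applies when $k>0$, because then $s<2\delta$. We obtain
\[
0\ge\Big[P|_u+P|_v+k\big(\ell(a)+\ell(b)-s\big)-2P(S)\Big]+\sum_{w\in S}\Big[P|_w+k(T^u_w+T^v_w)-P(S)-ks\Big].
\]
Since $P(S)+ks=\Lambda+\Delta$, every term of the sum is nonnegative by Lemma~\ref{lem:others}. Since $P(S)=h(s)+\Delta$, the first bracket is at least $-2\Delta>0$ by Lemma~\ref{lem:partners}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
For every $(u,v)\in M^*$, Lemma~\ref{lem:main} gives $\E[\alpha_u+\alpha_v]=P(W)\ge1-g=0.606$. Now apply Lemma~\ref{lem:dual}.
\end{proof}

\section{Conclusion and Open Questions}

On bipartite graphs, an adversary can reproduce the worst preferences through vertex degrees, and \mrg and \rdo have the same ratio $\Gamma$. On general graphs uniform choices limit the damage done by odd cycles, and the two ratios differ.

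We have not determined the ratio of \mrg on general graphs. It lies between $0.606$ and $\Gamma$, and we know of no graph on which it is below $\Gamma$. Is it equal to $\Gamma$? The ratio of \rdo on general graphs is also open. Finally, it would be interesting to know whether compensation that depends on degrees can be used for edge-weighted graphs or in the fully online model of~\cite{HKTWZZ}.

\begin{thebibliography}{99}

\bibitem{ADFS} J.~Aronson, M.~Dyer, A.~Frieze, and S.~Suen. Randomized greedy matching II. \emph{Random Structures \& Algorithms}, 6(1), 1995.

\bibitem{CCWZ} T.-H.~H. Chan, F.~Chen, X.~Wu, and Z.~Zhao. Ranking on arbitrary graphs: Rematch via continuous linear programming. \emph{SIAM Journal on Computing}, 47(4), 2018.

\bibitem{DRSY} M.~Derakhshan, M.~Roghani, M.~Saneian, and T.~Yu. Improved approximation for Ranking on general graphs. In \emph{SODA}, 2026. arXiv:2511.06504.

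\bibitem{DY} M.~Derakhshan and T.~Yu. A unified framework for analysis of randomized greedy matching algorithms. arXiv:2604.00331, 2026.

\bibitem{DJK} N.~R. Devanur, K.~Jain, and R.~D. Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. In \emph{SODA}, 2013.

\bibitem{DF} M.~Dyer and A.~Frieze. Randomized greedy matching. \emph{Random Structures \& Algorithms}, 2(1), 1991.

\bibitem{GT} G.~Goel and P.~Tripathi. Matching with our eyes closed. In \emph{FOCS}, 2012.

\bibitem{HKTWZZ} Z.~Huang, N.~Kang, Z.~G. Tang, X.~Wu, Y.~Zhang, and X.~Zhu. Fully online matching. \emph{Journal of the ACM}, 67(3), 2020.

\bibitem{HSWZ} Z.~Huang, E.~Sun, X.~Wu, and J.~Zhao. Edge-weighted matching in the dark. In \emph{FOCS}, 2025. arXiv:2507.19366.

\bibitem{KVV} R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani. An optimal algorithm for on-line bipartite matching. In \emph{STOC}, 1990.

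\bibitem{Kurtz} T.~G. Kurtz. Solutions of ordinary differential equations as limits of pure jump Markov processes. \emph{Journal of Applied Probability}, 7(1), 1970.

\bibitem{MY} M.~Mahdian and Q.~Yan. Online bipartite matching with random arrivals: An approach based on strongly factor-revealing LPs. In \emph{STOC}, 2011.

\bibitem{PT} B.~Peng and Z.~G. Tang. Harmonic Ranking for edge-weighted oblivious matching. arXiv:2608.12176, 2026.

\bibitem{PS} M.~Poloczek and M.~Szegedy. Randomized greedy algorithms for the maximum matching problem with new analysis. In \emph{FOCS}, 2012.

\bibitem{TWZ} Z.~G. Tang, X.~Wu, and Y.~Zhang. Towards a better understanding of randomized greedy matching. In \emph{STOC}, 2020. arXiv:1907.05135.

\end{thebibliography}

\appendix

\section{Hardness Results}

\subsection{\mrg on Bipartite Graphs: the Bound $0.64$}\label{app:num}

We apply Lemma~\ref{lem:upper} with $r=0.64$, $T=\sigma=0.53$ and
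\[
g(t)=0.36+0.08t+0.07t^2+0.083t^3+0.106t^4+0.38t^5 .
\]
Integration gives $A(0.53)<0.2095$. Hence $\Ls(T,T)=2A(0.53)+0.47^2<0.6399$.

For a polynomial $g(t)=\sum_nc_nt^n$, the definition of $\La$ gives
\[
\La(\theta,\theta/2)=1-\theta+\frac{\theta^2}8+\sum_nc_n\theta^n\big(-1+\lambda_n\theta-\nu_n\theta^2\big),
\]
where
\[
\lambda_n=\frac32+\frac{1+2^{-n-1}}{n+1},\qquad\nu_n=\frac{n+2}{2(n+1)}-\frac{1-2^{-n-2}}{(n+1)(n+2)}.
\]
For our $g$ the constant term is $0.64$, and the coefficients of $\theta$ and $\theta^2$ vanish. Those of $\theta^3$ and $\theta^4$ are $-0.000083\ldots$ and $-0.00065\ldots$. Rounding the last three coefficients up, we get
\[
\La(\theta,\theta/2)\le0.64+\theta^5\big(-0.2469+0.5743\,\theta-0.2126\,\theta^2\big).
\]
The quadratic increases on $[0,0.53]$ and is below $-0.002$ at $0.53$. So $\La(\theta,\theta/2)\le0.64$ on $[0,T]$, and the ratio of \mrg on bipartite graphs is at most $0.64$.

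\subsection{\rdo on General Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:rdo}]
Let $N$ be a multiple of $18$. Take $N$ copies of the four-vertex example of~\cite{TWZ}, with edges $ab$, $ac$, $bc$ and $cd$. Add a clique $K$ on $7N/18$ vertices, give each vertex of $K$ its own pendant neighbor, and join every copy of $d$ to all of $K$. This graph has a perfect matching of size $43N/18$.

The vertices $a$ and $b$ rank $c$ first. The vertices $c$ and $d$ rank each other last. The vertices of $K$ rank $K$ ahead of all other vertices. As long as $c$ is free, so are $a$ and $b$. Hence $c$ never chooses $d$, and a copy contains two matched edges only if $d$ chooses $c$.

Generate the decision order by independent exponential times of rate $1$. Let $X$ be the number of free vertices of $K$, and let $Y$ be the number of copies of $d$ that have not acted. While $X\ge2$, the following are the only steps that affect $X$ or $Y$.
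\begin{itemize}
\item At rate $X$, a vertex of $K$ chooses another one, and $X$ drops by two.
\item At rate $X$, a pendant vertex chooses its neighbor, and $X$ drops by one.
\item At rate $Y$, a copy of $d$ chooses a vertex of $K$, and $X$ and $Y$ both drop by one.
\end{itemize}
The jumps are bounded and the rates are linear. By Kurtz's law of large numbers~\cite{Kurtz}, such a chain, divided by $N$, converges in probability to the solution of its drift equation, uniformly on bounded time intervals. Here $Y/N$ tends to $e^{-t}$, and $X/N$ tends to the solution of $x'=-3x-e^{-t}$ with $x(0)=7/18$, as long as that solution is positive. It is
\[
x(t)=\tfrac89e^{-3t}-\tfrac12e^{-t},
\]
which reaches zero at $t^*=\ln(4/3)$. Integrating the equation gives $3\int_0^{t^*}x=\frac7{18}-\frac14=\frac5{36}$. So the expected number of matched edges that meet $K$ is
\[
N\int_0^{t^*}\big(2x+e^{-t}\big)\,dt+o(N)=\Big(\frac5{54}+\frac14\Big)N+o(N).
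\]

A vertex $d$ chooses $c$ only if $K$ has no free vertex and $d$ is the first of its copy to act. This has probability at most $\frac14e^{-4t^*}+o(1)=\frac{81}{1024}+o(1)$. As $N\to\infty$, the ratio of \rdo is therefore at most
\[
\frac{18}{43}\Big(\frac5{54}+\frac14+1+\frac{81}{1024}\Big)=0.5951\ldots<0.596 .\qedhere
\]
\end{proof}

\end{document}
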